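# Statistical-Computational Gaps from Adaptive Rotations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brennan and Bresler derived tight computational lower bounds for many statistical problems from variants of the planted clique conjecture. Their bound for recovering a planted dense subgraph needs a semirandom adversary. Their bounds for negative sparse PCA and for mixed and robust sparse regression need sparsity $k=o(n^{1/6})$. We remove both restrictions without strengthening the hardness assumptions.

First, we prove the planted dense subgraph recovery conjecture in the dense regime, assuming that $k$-partite planted clique is hard. Second, we show that ordinary planted clique gives the tight barrier for sparse PCA, with a spike of either sign, for all $k=o(\sqrt{\min\{n,d\}})$. Third, we extend the regression lower bounds to the same range. The common technique is to rotate a Gaussian instance by linear maps that depend on data the reduction has already generated.

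# Part I. Summary of Results

## 1 Introduction

Many high-dimensional estimation problems appear to require a stronger signal of efficient algorithms than of exhaustive search. Since the work of Berthet and Rigollet [BR13], average-case reductions have been used to trace such gaps to a few hardness assumptions, chiefly planted clique. Brennan and Bresler [BB20] greatly extended this approach by allowing some information about the clique to leak, for instance that it has one vertex in each part of a known partition.

Two obstacles remained in their work. The first concerns problems where detection is easier than recovery. A reduction that maps a hard testing problem to the usual null and planted distributions cannot pass the detection threshold. For planted dense subgraph, [BB20] reached the conjectured recovery threshold only by letting an adversary delete edges.

The second concerns negative correlations. These were produced in [BB20] by inverting a Wishart matrix, which preserves the Wishart law only in low dimension. This forces $k=o(n^{1/6})$ in three of the main theorems. Section 5 of that paper asks whether $1/6$ can be raised toward $1/2$.

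**Question 1.1.** *Do these lower bounds hold without the adversary and without the restriction on sparsity?*

### 1.1 Overview

We answer both parts affirmatively. The table suppresses logarithmic factors, and its last three rows assume $k=o(\sqrt d)$.

| Problem | Previous reductions | This paper |
|---|---|---|
| Dense subgraph recovery, dense regime, from $k$-PC | $\mathrm{snr}\ll (n/k^2)^{3/2}$ [BJ23]; $\mathrm{snr}\ll n/k^2$ with an adversary [BB20] | $\mathrm{snr}\ll n/k^2$, no adversary |
| Negative sparse PCA, from PC | $k\ll n^{1/6}$ [BB20] | $k\ll n^{1/2}$ |
| Mixed and robust sparse regression, from $k$-BPC | $k\ll n^{1/6}$ [BB20] | $k\ll n^{1/2}$ |
| Mixed sparse regression, from PC | not treated in [BB20] | $k\le n^{1/4}$ |

Part I states the assumptions and results and explains the ideas. Part II constructs the reductions. Part III deduces the lower bounds.

## 2 Planted Clique and Hardness Assumptions

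A sequence of testing problems is *hard* if every randomized polynomial-time test has Type I+II error at least $1-o(1)$. A *transversal* of a partition is a set with exactly one element in each part. In each problem below, the null hypothesis is that all possible edges appear independently with probability $1/2$.

- **PC**$(N,\kappa)$. A clique is planted on a uniform $\kappa$-subset of $[N]$.
- **$k$-PC**$(N,\kappa)$. A clique is planted on a uniform transversal of a known partition of $[N]$ into $\kappa$ equal parts.
- **$k$-BPC**$(m,N,k,\kappa)$. In an $m\times N$ bipartite graph, a biclique is planted between a uniform $k$-subset of $[m]$ and a uniform transversal of a known partition of $[N]$ into $\kappa$ equal parts.

**Conjecture 2.1** (planted clique, and Conjecture 2.3 of [BB20]). *PC and $k$-PC are hard if $\kappa=o(\sqrt N)$. The problem $k$-BPC is hard if $m$ and $N$ are polynomially related, $k=o(\sqrt m)$ and $\kappa=o(\sqrt N)$.*

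Each theorem uses only one of these three statements. The *weak $k$-PC conjecture*, used in [BJ23], asserts hardness only when $\kappa\le N^{1/2-\Omega(1)}$. Hirahara and Shimizu [HS24] prove that many variants of the planted clique conjecture are equivalent. We do not use their results.

## 3 Problems and Statistical-Computational Gaps

Throughout, $c$ and $C$ denote sufficiently small and sufficiently large positive universal constants. Our lower bounds hold along every parameter sequence that satisfies the stated conditions.

### 3.1 Planted Dense Subgraph and the Recovery Conjecture

In PDS$(n,k,P_1,P_0)$, a uniform $k$-subset $S\subseteq[n]$ is hidden. Edges appear independently, with probability $P_1$ inside $S$ and $P_0$ elsewhere. Write
$$\mathrm{snr}=\frac{(P_1-P_0)^2}{P_0(1-P_0)}.$$
In the Gaussian analogue, *submatrix localization*, one observes $\gamma\mathbf 1_S\mathbf 1_S^\top$ plus i.i.d. $\mathcal N(0,1)$ noise, and $\mathrm{snr}=\gamma^2$.

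Let $k\ge\sqrt n$ and ignore logarithms. Counting edges detects $S$ once $\mathrm{snr}\gg n^2/k^4$, and this is optimal under PC [MW15, HWX15, BBH18]. Exhaustive search recovers $S$ once $\mathrm{snr}\gg 1/k$. Known efficient recovery algorithms need $\mathrm{snr}\gg n/k^2$ [CX16, HWX18]. The *recovery conjecture* [CX16, HWX15] says that this last condition is necessary.

The conjecture has been proved for low-degree polynomials [SW22, SW25] and derived from a low-degree heuristic [Li26]. Reductions have reached the threshold in modified models, with dependent noise [CLR17] or with an adversary [BB20, Theorem 3.4]. For PDS itself, the best reduction we know is due to Bresler and Jiang [BJ23]. It gives hardness for $\mathrm{snr}\ll(n/k^2)^{3/2}$, which is below the statistical limit once $k\gg n^{3/4}$.

**Theorem 3.1 (Lower Bounds for Recovery in PDS).** *Let $\sqrt n\le k\le n/4$ and $0<P_0<P_1<1$. Let $\hat S$ be the $k$-set output by any randomized polynomial-time algorithm for PDS$(n,k,P_1,P_0)$.*

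1. *Suppose $\min\{P_0,1-P_0\}=\Omega(1)$ and $\mathrm{snr}\le n/(k^2\log^6 n)$. The $k$-PC conjecture implies*
$$\mathbb P\Big[\,|\hat S\cap S|\ge\Big(\frac{2k}{n}+\frac{\log^2 n}{n^{1/4}}\Big)k\,\Big]=o(1).$$
2. *Suppose $\min\{P_0,1-P_0\}\ge n^{-o(1)}$ and $\mathrm{snr}\le n^{1-\alpha}/k^2$ for a constant $\alpha\in(0,1)$. The weak $k$-PC conjecture implies $\mathbb P[\,|\hat S\cap S|\ge(2k/n+\eta)k\,]=o(1)$ for every constant $\eta>0$.*

*Both statements also hold for submatrix localization.*

A random guess finds a $k/n$ fraction of $S$. So for $k=o(n)$, the theorem rules out recovering any constant fraction. A semirandom adversary may choose to do nothing, so the theorem also covers semirandom recovery.

### 3.2 Sparse PCA with a Spike of Either Sign

Let $v=k^{-1/2}\mathbf 1_S$ for a uniform $k$-subset $S\subseteq[d]$. The problem SPCA$(n,k,d,\theta)$ is to test whether $n$ samples come from $\mathcal N(0,I_d)$ or from $\mathcal N(0,I_d+\theta vv^\top)$. Negative sparse PCA is the case $\theta<0$. Thresholding the empirical variances succeeds when $|\theta|\ge Ck\sqrt{\log d/n}$.

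For $\theta<0$, a matching lower bound is known for $k=o(n^{1/6})$. It is proved from bipartite PC in [BB20, Theorem 3.5], and Section 13.2 there observes that PC suffices. For $\theta>0$, the reductions from PC in [BB19] leave open part of the phase diagram with $d\ll n\ll d^3$ and $k\gg n^{1/6}$, as charted in [BH25].

**Theorem 3.2 (Lower Bounds for SPCA).** *Let $n$ and $d$ be polynomially related and let $k=o(\sqrt{\min\{n,d\}})$. The PC conjecture implies that SPCA$(n,k,d,\theta)$ is hard whenever*
$$|\theta|\le \frac{ck}{\sqrt{n\log n}}.$$

This is tight up to a factor $O(\log n)$.

### 3.3 Mixtures of Sparse Linear Regressions and Robustness

With $v$ as above, let $\mathrm{LR}(\tau v)$ be the law of $(X,y)$, where $X\sim\mathcal N(0,I_d)$ and $y=\tau\langle v,X\rangle+\mathcal N(0,1)$. As in [BB20], we observe $n$ samples, and the null law of each is $\mathcal N(0,I_d)\otimes\mathcal N(0,1+\tau^2)$. There are three alternatives.

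- In **MSLR**, the samples come from $\frac12\mathrm{LR}(\tau v)+\frac12\mathrm{LR}(-\tau v)$.
- In **USLR**, they come from $\mathrm{LR}(\tau v)$. Under both hypotheses only $(X,|y|)$ is observed.
- In **RSLR**, they come from $(1-\epsilon)\mathrm{LR}(\tau v)+\epsilon\mathcal D$. The outlier law $\mathcal D$ is chosen adversarially and may depend on $v$.

The barriers $n\approx k^2/\tau^4$ and $n\approx k^2\epsilon^2/\tau^4$ were established for $k=o(n^{1/6})$ in [BB20, Theorems 3.6 and 3.7]. Lou, Bresler and Pananjady [LBP25] later transferred hardness from MSLR to sparse phase retrieval.

**Theorem 3.3 (Lower Bounds for MSLR, USLR and RSLR).** *Let $n$ and $d$ be polynomially related and let $k=o(\sqrt{\min\{n,d\}})$.*

1. *Suppose $n^{-1/2}\le\epsilon\le1/2$ and $\tau^2\le c\,\epsilon k/(\sqrt n\log^4 n)$. The $k$-BPC conjecture implies that RSLR is hard. With $\epsilon=1/2$, it implies that MSLR and USLR are hard.*
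2. *Suppose $k\le n^{1/4}$ and $\tau^2\le ck/(\sqrt n\log^{3/2}n)$. The PC conjecture implies that MSLR and USLR are hard.*

The first part answers the question of [BB20] with exponent $1/2$. The second shows that their entire range for MSLR requires no leakage.

## 4 Technical Overview

**Adaptive rotations.** The dense Bernoulli rotations of [BB20] apply a linear contraction to a Gaussian observation and then add noise to restore the identity covariance. The resulting noise is independent of the contraction. We use this fact with contractions built from earlier data.

**Posterior resampling.** Let $u=\mathbf 1_S$. Rotations from $k$-PC can produce a centered spike $(u-p)(u-p)^\top$ at the recovery threshold, where $p$ is the mean of $u$. Centered designs of this kind appear in [BB20, BJ23]. To obtain $uu^\top$ we must add the cross term $up^\top+pu^\top$, and this term leaks information about $u$.

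We generate the leak first, using a decoy community. The leak moves the posterior mean, so a further cross term is needed, which leaks a little more. Below the recovery threshold these corrections can be made to shrink geometrically. After $O(\log n)$ rounds we discard the decoy and let the hidden clique select a new community from the posterior. The leak is then exactly as consistent with the new community as it was with the decoy.

The ingredients have precedents. The Gaussian observations form a discrete stochastic localization process [Eld13, EM22]. Exchanging a signal for a posterior sample is the Nishimori identity. The repeated conditioning resembles Bolthausen's analysis of message passing [Bol14]. What is new, to our knowledge, is their use to generate the cross terms in a reduction.

**Signed spikes.** Given a noisy copy of $vv^\top$, we sample a Gaussian matrix $X$ and rotate to get a noisy copy of $vv^\top X$. Adding this to $X$ changes the variance along $v$ to first order, with a sign of our choice. No approximation of Wishart laws is needed. A two-step version works for bipartite inputs.

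## 5 Further Directions and Open Problems

Theorem 3.1 does not cover polynomially small $P_0$, because thresholding a Gaussian far in its tail loses signal. The recovery conjecture remains open there. Our proof also uses the partition in $k$-PC, and a direct reduction from PC would be of interest.

Theorem 3.2 does not reach spikes near $-1$, which are used in [KKMR24, BDT24] as evidence of hardness for sparse regression. We do not improve the remaining lower bounds of [BB20], such as those for tensor PCA and robust sparse mean estimation.

# Part II. Average-Case Reduction Techniques

## 6 Preliminaries

We use the computational model of [BB20, Section 6.2]. Explicit real expressions can be evaluated, and Gaussian and biased Bernoulli variables can be sampled. Algorithms know the problem parameters. We take $n$ sufficiently large and set
$$\Lambda=4\sqrt{\log n},\qquad R=6\sqrt n.$$

The symbol $\|\cdot\|$ denotes the Euclidean or operator norm. Operator norms of maps between matrix spaces are taken with respect to Frobenius norms. A vector or matrix is *standard* if its entries are i.i.d. $\mathcal N(0,1)$. It is *fresh* for a $\sigma$-field if it is standard and independent of that $\sigma$-field.

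**Fact 6.1** ([DS01]). *A standard $a\times a'$ matrix has norm at most $\sqrt a+\sqrt{a'}+t$ with probability at least $1-e^{-t^2/2}$. In particular, if $a\le2n$ and $a'\le n$, its norm is at most $R$ with probability at least $1-e^{-n}$.*

**Fact 6.2.** *Let $\Gamma$ have at most $b\le2n$ rows and at most $b$ columns. Suppose its entries are independent and centered, have variance at most $\sigma^2$, and are bounded in absolute value by $L$. If $L^2\log n\le\sigma^2b$, then $\|\Gamma\|\le6\sigma\sqrt{b\log n}$ with probability at least $1-4n^{-5}$.*

Indeed, the matrix Bernstein inequality [Tro12, Theorem 1.6] gives
$$\mathbb P[\|\Gamma\|\ge t]\le2b\exp\Big(-\frac{t^2/2}{\sigma^2b+Lt/3}\Big),$$
and the exponent is at most $-6\log n$ at the stated value of $t$.

**Fact 6.3** (Gaussian rejection kernels; [BBH18, Lemma 5.4], [BB20, Lemma 7.1]). *For $\mu_0=c/\sqrt{\log n}$, there is a $\mathrm{poly}(n)$-time randomized map that sends the bit $1$ to $\mathcal N(\mu_0,1)$ and a fair bit to $\mathcal N(0,1)$, each within total variation $O(n^{-3})$.*

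## 7 Adaptive Rotations and Reduction Preprocessing

For a linear map $\mathcal L$ with $\|\mathcal L\|\le1$, define
$$\mathrm{Rot}(\mathcal L,V)=\mathcal LV+(I-\mathcal L\mathcal L^*)^{1/2}W',$$
where $W'$ is a newly sampled standard vector. If $\|\mathcal L\|>1$, the call *fails* and uses the zero map in place of $\mathcal L$. The next lemma is the calculation in [BB20, Lemma 8.1], stated conditionally.

**Lemma 7.1 (Adaptive Rotations).** *Let $V=a+W$. Suppose that $a$ and $\mathcal L$ are $\mathcal F$-measurable and that $W$ is fresh for $\mathcal F$. Then*
$$\mathrm{Rot}(\mathcal L,V)=\mathbf 1\{\|\mathcal L\|\le1\}\,\mathcal La+Z,$$
*where $Z$ is fresh for $\mathcal F$.*

*Proof.* Condition on $\mathcal F$, and let $\mathcal L$ denote the map actually used. The noise $\mathcal LW+(I-\mathcal L\mathcal L^*)^{1/2}W'$ is centered Gaussian with identity covariance. Its conditional law therefore does not depend on $\mathcal F$. ∎

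We now convert the graph problems to Gaussian ones, using the known techniques of planting diagonals [BBH19] and cloning [BBH18]. Put $\mu=\mu_0/\sqrt6$, so that $\mu=c_0/\sqrt{\log n}$ for a universal constant $c_0$.

Let $x$ be the indicator of a uniform $k$-subset of $[m]$. Independently, let $z$ be the indicator of a uniform transversal of a partition $E_1,\dots,E_\kappa$ of $[\kappa b]$ into parts of size $b$. A *Gaussian source with signal $K$* consists of three matrices
$$M_i=\mu K+W_i,\qquad i=1,2,3,$$
where the $W_i$ are standard and independent of each other and of $K$. Under the null hypothesis, $K=0$.

**Lemma 7.2 (Gaussian Sources).** *Suppose $m,\kappa b\le2n$, $k=o(\sqrt m)$ and $\kappa=o(b)$. There are $\mathrm{poly}(n)$-time reductions, with total variation error $o(1)$ under both hypotheses:*

1. *from PC$(m/4,k)$ to the source with signal $xx^\top$, if $4\mid m$;*
2. *from $k$-PC$(\kappa b/4,\kappa)$ to the source with signal $zz^\top$, if $4\mid b$;*
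3. *from $k$-BPC$(m,\kappa b,k,\kappa)$ to the source with signal $xz^\top$.*

*Proof.* In case 1, sample $m$ fair bits as the diagonal of a symmetric binary matrix. Except with probability $e^{-m/8}$, at least $m/4$ of them are ones. Place the input vertices on these positions by a uniform injection, and fill the remaining off-diagonal entries with fair bits. Under the null hypothesis, all entries on and above the diagonal are then independent fair bits, up to the failure probability.

Under the alternative, compare the result with the ideal matrix, which has ones on the support of $xx^\top$ and fair bits elsewhere. In both, the diagonal is exchangeable, and given the diagonal the clique is a uniform $k$-subset of its ones. The off-diagonal entries have the same conditional law. So it suffices to compare $\mathrm{Bin}(m,\frac12)$ with $k+\mathrm{Bin}(m-k,\frac12)$.

The likelihood ratio of $1+\mathrm{Bin}(\ell-1,\frac12)$ to $\mathrm{Bin}(\ell,\frac12)$ at $j$ is $2j/\ell$, so their $\chi^2$ divergence is $1/\ell$. Applying this $k$ times bounds the total variation by $k/(2\sqrt{m-k})=o(1)$.

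In case 2, perform the same construction within each part. The failure probability is at most $\kappa e^{-b/8}=o(1)$. The $\chi^2$ divergence between the diagonals is $(1+1/b)^\kappa-1=o(1)$. Case 3 needs no diagonal.

Now apply Fact 6.3 to each of the $O(n^2)$ independent entries, at total cost $O(1/n)$. Rotating a variable $\mathcal N(a,1)$ by $t\mapsto(t,\dots,t)/\sqrt6\in\mathbb R^6$ gives six independent variables $\mathcal N(a/\sqrt6,1)$. These suffice to fill an entry and its transposed entry in all three matrices. ∎

Whenever $\kappa\le\sqrt n/\log n$ has been chosen, we set $b=4\lceil n/(4\kappa)\rceil$. Then $n/\kappa\le b\le2n/\kappa$ and $\kappa=o(b)$. We also fix a partition $I_1,\dots,I_\kappa$ of $[n]$ into sets of size at most $b$.

## 8 Side Information and Posterior Resampling

### 8.1 Generating the Cross Terms

Write $\operatorname{logit}t=\log(t/(1-t))$.

> **Algorithm Side-Information**
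>
> *Inputs:* $u\in\{0,1\}^n$, $\rho\in(0,1)$ and $\gamma>0$.
>
> Set $D=\lceil\log n\rceil$, $s_t=4^{-t}/\Lambda$, $p_{-1}=0$ and $p_0=\rho\mathbf 1$. For $t=1,\dots,D$:
>
> 1. Put $\Delta_t=p_{t-1}-p_{t-2}$.
> 2. Sample $V_t=s_tu+g_t$, with $g_t$ a new standard vector.
> 3. Compute $B_t=\mathrm{Rot}(\mathcal L_t,V_t)$, where $\mathcal L_t(a)=\gamma\sqrt{2D}\,s_t^{-1}(a\Delta_t^\top+\Delta_ta^\top)$.
> 4. Define $p_t$ by $\operatorname{logit}p_{t,i}=\operatorname{logit}p_{t-1,i}+s_tV_{t,i}-s_t^2/2$.
>
> Output $p=p_{D-1}$, $q=p_D$ and $B=D^{-1/2}\sum_{t=1}^DB_t$.

**Lemma 8.1 (Side Information).** *Suppose $u\sim\mathrm{Bern}(\rho)^{\otimes n}$ and $\gamma\rho\sqrt n\le1/(128\log n)$. Then:*

1. *Given $(p,q,B)$, the coordinates of $u$ are independent with means $q_i$.*
2. *With probability $1-O(n^{-3})$, every $i$ satisfies $p_i,q_i\le2\rho$ and $|p_i-q_i|\le2\rho/n$.*
3. *The pair $\big(u,\;B-\sqrt2\gamma(up^\top+pu^\top)\big)$ is within total variation $O(n^{-3})$ of $(u,Z)$, where $Z$ is standard and independent of $u$.*

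*Proof.* The $s_t$ are deterministic. By Bayes' rule, given $V_1,\dots,V_D$ the coordinates of $u$ are independent with means $q_i$. The outputs are functions of these observations and of independent randomness, and they include $q$. This proves (1).

With probability $1-O(n^{-3})$, we have $|g_{t,i}|\le\Lambda-\frac12$ for all $t$ and $i$. Call this event $\mathcal G$. On $\mathcal G$, the increment in Step 4 satisfies
$$|s_tV_{t,i}-s_t^2/2|\le s_t|g_{t,i}|+s_t^2/2\le4^{-t}.$$
So all the log-odds stay within $1/3$ of $\operatorname{logit}\rho$. On that interval, the logistic function and its derivative are both at most $e^{1/3}\rho\le2\rho$. Hence
$$p_{t,i}\le2\rho,\qquad|p_{t,i}-p_{t-1,i}|\le2\rho\,4^{-t}\qquad(1\le t\le D).$$
Since $4^{-D}\le1/n$, this proves (2).

On $\mathcal G$ we also have $\|\Delta_t\|\le8\rho\sqrt n\,4^{-t}$ for every $t$, including $t=1$. Using $D\le2\log n$,
$$\|\mathcal L_t\|\le\frac{2\gamma\sqrt{2D}\,\|\Delta_t\|}{s_t}\le128\,\gamma\rho\sqrt n\log n\le1.$$
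Thus no rotation fails on $\mathcal G$.

Let $\mathcal F_t$ be generated by $u$ and the first $t-1$ rounds. The map $\mathcal L_t$ is $\mathcal F_t$-measurable, and $g_t$ is fresh for $\mathcal F_t$. By Lemma 7.1,
$$Z_t:=B_t-\mathbf 1\{\|\mathcal L_t\|\le1\}\,\mathcal L_t(s_tu)$$
is fresh for $\mathcal F_t$. The matrices $Z_1,\dots,Z_{t-1}$ are $\mathcal F_t$-measurable. Therefore $Z_1,\dots,Z_D$ are standard and independent of each other and of $u$. It follows that $Z=D^{-1/2}\sum_tZ_t$ is standard and independent of $u$.

Finally, $\sum_t\Delta_t=p$. So on $\mathcal G$ we have $B=\sqrt2\gamma(up^\top+pu^\top)+Z$, which proves (3). ∎

The matrix $Z$ need not be independent of $p$. We will use only its independence from $u$.

### 8.2 Reduction to Submatrix Localization

> **Algorithm Posterior-Rotations**
>
> *Inputs:* $M\in\mathbb R^{\kappa b\times\kappa b}$, $\rho=k/n$ and $\gamma>0$.
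>
> 1. *Decoy.* Sample $u^*\sim\mathrm{Bern}(\rho)^{\otimes n}$. Run Side-Information on $u^*$ to get $(p,q,B)$.
> 2. *Design.* For each $j\in[\kappa]$ and $a\in E_j$, independently sample $U_a\sim\bigotimes_{i\in I_j}\mathrm{Bern}(q_i)$. Let $A\in\mathbb R^{n\times\kappa b}$ have $a$th column equal to $U_a-p_{I_j}$ on $I_j$ and zero elsewhere.
> 3. *Rotate.* Compute $J=\mathrm{Rot}(\mathcal L,M)$, where $\mathcal L(M')=(\sqrt2\gamma/\mu)AM'A^\top$.
> 4. *Output* $Y=(B+J)/\sqrt2-\gamma pp^\top$, together with $A$ and $p$.

**Theorem 8.2 (Reduction to Submatrix Localization).** *Suppose*
$$\sqrt n\le k\le n/4,\qquad\kappa\le\frac{\sqrt n}{\log n},\qquad\gamma\le\frac{c\kappa}{k\log^{3/2}n}.$$
*Run Posterior-Rotations on $M=\mu zz^\top+W$ and define $u=p+Az$. Then:*

1. *The vector $u$ has law $\mathrm{Bern}(\rho)^{\otimes n}$ and is independent of $(z,W)$.*
2. *With probability $1-O(n^{-3})$, we have $\max_ip_i\le2\rho$ and $\|A\|^2\le162(k/\kappa)\log n$.*
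3. *The pair $(u,Y)$ is within total variation $O(n^{-3})$ of $(u,\gamma uu^\top+Z)$, where $Z$ is standard and independent of $u$.*

*Proof.* We have $\gamma\rho\sqrt n\le c/\log^{5/2}n$, so Lemma 8.1 applies.

Steps 1 and 2 do not read the input. Fix $(z,W)$, and let $a_j$ be the element of $E_j$ selected by $z$. The restriction of $u$ to $I_j$ is $U_{a_j}$. So given $(p,q,B)$, the coordinates of $u$ are independent Bernoulli variables with means $q_i$. By Lemma 8.1(1), for every value of $(z,W)$,
$$(u,p,q,B)\overset d=(u^*,p,q,B).\tag{8.1}$$
This proves (1).

Next, condition on values of $(p,q)$ satisfying Lemma 8.1(2). The matrix $A$ is block diagonal, with blocks indexed by $I_j\times E_j$. Each block is the sum of two matrices.

- The first is $(q-p)_{I_j}\mathbf 1^\top$, which has norm at most $2\rho b/n\le4\rho$.
- The second has independent centered entries, bounded by $1$ and with variance at most $2\rho$.

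Since $\rho b\ge k/\kappa\ge\log n$, Fact 6.2 applies to the second matrix. A union bound over blocks shows that, except with probability $O(n^{-4})$,
$$\|A\|\le6\sqrt{2\rho b\log n}+4\rho\le9\sqrt{\rho b\log n}.$$
As $\rho b\le2k/\kappa$, this proves (2).

On the event in (2), the assumption on $\gamma$ gives $\|\mathcal L\|\le\sqrt2\gamma\|A\|^2/\mu\le1$. Apply Lemma 7.1, with $\mathcal F$ generated by $z$ and Steps 1 and 2. Outside an event of probability $O(n^{-3})$,
$$J=\sqrt2\gamma(u-p)(u-p)^\top+Z_0,$$
where $Z_0$ is fresh for $\mathcal F$.

Put $Z'=B-\sqrt2\gamma(up^\top+pu^\top)$, which is $\mathcal F$-measurable. By (8.1) and Lemma 8.1(3), the triple $(u,Z',Z_0)$ is within $O(n^{-3})$ of a triple with independent components whose last two are standard. When the rotation succeeds,
$$Y=\gamma\big[up^\top+pu^\top+(u-p)(u-p)^\top-pp^\top\big]+\frac{Z'+Z_0}{\sqrt2}=\gamma uu^\top+\frac{Z'+Z_0}{\sqrt2}.$$
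This proves (3). ∎

## 9 Producing Signed Covariance Spikes

### 9.1 Symmetric Inputs

> **Algorithm Signed-Spike**
>
> *Inputs:* $M\in\mathbb R^{m\times m}$, a signal level $\ell>0$ and targets $\theta_1,\dots,\theta_n$.
>
> 1. Put $t_i=\sqrt{1+2\theta_i}-1$ and sample a standard $X\in\mathbb R^{m\times n}$.
> 2. Compute $V=\mathrm{Rot}(\mathcal L,M)$, where $\mathcal L(M')=\ell^{-1}M'X\operatorname{diag}(t_1,\dots,t_n)$.
> 3. Output $Y=(X+V)/\sqrt2$.

**Theorem 9.1 (Reduction to Spiked Covariance).** *Let $m\le n$, let $v\in\mathbb R^m$ be a unit vector, and suppose $|\theta_i|\le\min\{1/2,\ell/(2R)\}$ for all $i$. Let $W$ be standard. If $M=\ell vv^\top+W$, then the law of $Y$ is within total variation $e^{-n}$ of*
$$\bigotimes_{i=1}^n\mathcal N(0,I_m+\theta_ivv^\top).$$
*If $M=W$, then $Y$ is standard.*

*Proof.* We have $|t_i|\le2|\theta_i|\le\ell/R$. So the rotation succeeds whenever $\|X\|\le R$, which has probability at least $1-e^{-n}$. By Lemma 7.1, on this event the $i$th column of $Y$ equals
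$$\frac{(I+t_ivv^\top)X_i+Z_i}{\sqrt2},$$
where $Z$ is standard and independent of $X$. Unconditionally, the displayed vectors are independent centered Gaussians with covariances
$$\tfrac12\big[(I+t_ivv^\top)^2+I\big]=I+(t_i+t_i^2/2)vv^\top=I+\theta_ivv^\top.$$
If $M=W$, then $V=Z$ always, so $Y$ is standard. ∎

The theorem places no sparsity condition on $v$. Adding independent antisymmetric noise and rescaling converts a spiked Wigner matrix to the required form. So the theorem also maps the spiked Wigner model to the spiked covariance model for every $n\ge m$, with $\theta\asymp\ell/\sqrt n$ as long as $\theta\le1/2$. Reductions in the opposite direction are given in [BH25].

### 9.2 Bipartite Inputs

> **Algorithm Bipartite-Negative-Spike**
>
> *Inputs:* $M_1,M_2\in\mathbb R^{m\times N}$ and a target $\theta\ge0$.
>
> 1. Put $\beta=\mu/R$. Choose $\beta'\in[0,\beta/2]$ such that $\theta=t-t^2/2-\beta't/(2\beta)$, where $t=\beta\beta'k\kappa$.
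> 2. Sample a standard $X\in\mathbb R^{m\times n}$.
> 3. Compute $U=\mathrm{Rot}\big(M\mapsto(\beta/\mu)M^\top X,\;M_1\big)$.
> 4. Compute $V=\mathrm{Rot}\big(M\mapsto(\beta'/\mu)MU,\;M_2\big)$.
> 5. Output $Y=(X-V)/\sqrt2$.

**Theorem 9.2 (Reduction to Negative Sparse PCA).** *Let $m\le n$ and $N\le2n$. Let $x\in\{0,1\}^m$ and $z\in\{0,1\}^N$ have $k$ and $\kappa$ ones, where $k\kappa\le n$. Put $v=x/\sqrt k$ and suppose*
$$0\le\theta\le\frac{\mu^2k\kappa}{144n}.$$
*Let $W_1,W_2$ be independent and standard. If $M_i=\mu xz^\top+W_i$, then $Y$ is within total variation $2e^{-n}$ of $\mathcal N(0,I_m-\theta vv^\top)^{\otimes n}$. If $M_i=W_i$, then $Y$ is standard.*

*Proof.* The right side of the equation in Step 1 is quadratic in $\beta'$ and vanishes at zero. At $\beta'=\beta/2$, we have $t=\mu^2k\kappa/(72n)\le1/72$, and the right side is $t(3/4-t/2)\ge t/2$. So a solution exists and can be computed.

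Apply Lemma 7.1 twice. There are standard matrices $Z_1,Z_2$, with $X,Z_1,Z_2$ independent, such that when both rotations succeed,
$$U=\beta zx^\top X+Z_1,\qquad V=t\,vv^\top X+\beta'xz^\top Z_1+Z_2.$$
With probability at least $1-2e^{-n}$, both $\|X\|$ and $\|Z_1\|$ are at most $R$. Then the first rotation succeeds, and $\|U\|\le\mu\sqrt{k\kappa}+R\le2R$. Since $\beta'/\mu\le1/(2R)$, the second succeeds too.

On this event, $Y$ agrees with
$$\big[(I-tvv^\top)X-\beta'xz^\top Z_1-Z_2\big]/\sqrt2.$$
Unconditionally, this matrix has i.i.d. centered Gaussian columns. Using $\beta'^2k\kappa=\beta't/\beta$, their covariance is
$$\tfrac12\Big[(I-tvv^\top)^2+\frac{\beta't}{\beta}vv^\top+I\Big]=I-\theta vv^\top.$$
Under the null hypothesis, $V=Z_2$ always, so $Y$ is standard. ∎

# Part III. Computational Lower Bounds

## 10 Community Recovery

It remains to turn a recovery algorithm into a test. As in [BBH18, Section 10], we check its answer on an independent copy of the source. We also need to handle the fact that our reduction produces a community of binomial size.

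**Theorem 10.1 (From Recovery to Detection).** *Let $n,k,\kappa,\gamma$ be as in Theorem 8.2, and put $\eta=C\log n/\sqrt\kappa$. Suppose that a polynomial-time algorithm for submatrix localization outputs a $k$-set with $|\hat S\cap S|\ge(2k/n+\eta)k$ with probability at least a constant $\delta>0$. Then $k$-PC$(\kappa b/4,\kappa)$ has a polynomial-time test with Type I+II error at most $1-\delta/2+o(1)$.*

*Proof.* By Lemma 7.2, it suffices to test the Gaussian source with signal $zz^\top$. A *trial* consists of three steps.

1. Run Posterior-Rotations on $M_1$ to get $(Y,A,p)$.
2. Run the recovery algorithm on $Y$. Reject if it does not return a $k$-set $\hat S$ within its time bound.
3. Put $h=A^\top\mathbf 1_{\hat S}$. Accept if $h^\top M_2h>\Lambda\|h\|^2$.

The test performs $n$ trials on the same $M_1,M_2$, with independent internal randomness. It declares $H_1$ if any trial accepts.

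In each trial, $W_2$ is independent of $h$. So given $h$, we have $h^\top W_2h\sim\mathcal N(0,\|h\|^4)$. Under $H_0$, a trial therefore accepts with probability at most $e^{-\Lambda^2/2}=n^{-8}$. The Type I error is at most $n^{-7}$.

Under $H_1$, consider a single trial. Let $u=p+Az$, let $S$ be its support, and let $\mathcal E$ be the event $|S|=k$. The integer $k$ is a mode of $\mathrm{Bin}(n,k/n)$. By Chebyshev's inequality, at least $3/4$ of the mass lies within $2\sqrt k$ of it. Hence
$$\pi:=\mathbb P[\mathcal E]\ge\frac1{7\sqrt n}.$$
Given $\mathcal E$, the set $S$ is a uniform $k$-subset. By Theorem 8.2, with probability at least $\pi\delta-O(n^{-3})$, the event $\mathcal E$ occurs, recovery succeeds, and the bounds in Theorem 8.2(2) hold. In that case,
$$\langle h,z\rangle=\langle\mathbf 1_{\hat S},u-p\rangle\ge\eta k,\qquad\|h\|^2\le\frac{162k^2\log n}{\kappa}.$$
For $C$ large enough, this gives
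$$\frac{\mu\langle h,z\rangle^2}{\|h\|^2}\ge\frac{c_0\eta^2\kappa}{162\log^{3/2}n}>2\Lambda.$$
Since $h^\top M_2h=\mu\langle h,z\rangle^2+h^\top W_2h$, the trial then accepts unless $h^\top W_2h<-\Lambda\|h\|^2$. That event has probability at most $n^{-8}$.

The trials share their input, so we condition on it. Let
$$f=\mathbb P[\mathcal E\text{ occurs and the trial accepts}\mid z,M_1,M_2].$$
We have shown that $\mathbb Ef\ge3\pi\delta/4$ for large $n$. By Theorem 8.2(1), and because Posterior-Rotations does not read $M_2$, the event $\mathcal E$ is independent of $(z,M_1,M_2)$. So $f\le\pi$ almost surely. These two bounds imply
$$\mathbb P[f\ge\pi\delta/4]\ge\delta/2.$$
Given $(z,M_1,M_2)$, the trials are independent. When $f\ge\pi\delta/4$, they all reject with probability at most $e^{-n\pi\delta/4}=o(1)$. Thus the test has power at least $\delta/2-o(1)$. ∎

*Proof of Theorem 3.1.* We first reduce submatrix localization to PDS. Let $\Phi$ and $\varphi$ be the standard normal distribution function and density, and put
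$$\gamma=\Phi^{-1}(P_1)-\Phi^{-1}(P_0).$$
For $i<j$, include the edge $\{i,j\}$ when $Y_{ij}\ge-\Phi^{-1}(P_0)$. This maps submatrix localization with signal $\gamma$ exactly to PDS$(n,k,P_1,P_0)$, with the same hidden set.

In both parts of the theorem, $P_1-P_0\le\sqrt{\mathrm{snr}}=o(\min\{P_0,1-P_0\})$. The function $\varphi\circ\Phi^{-1}$ is concave and vanishes at $0$ and $1$, so it is at least $c\min\{t,1-t\}$. Therefore
$$\gamma=\int_{P_0}^{P_1}\frac{dt}{\varphi(\Phi^{-1}(t))}\le\frac{C\sqrt{\mathrm{snr}}}{\min\{P_0,1-P_0\}}.$$

For part 1, take $\kappa=\lfloor\sqrt n/\log n\rfloor$. Then $\gamma=O(\sqrt n/(k\log^3n))$, which satisfies the hypothesis of Theorem 8.2. Also $C\log n/\sqrt\kappa\le n^{-1/4}\log^2n$.

For part 2, take $\kappa=\lfloor n^{1/2-\alpha/4}\rfloor$. Then $\gamma\le n^{1/2-\alpha/2+o(1)}/k$, which again satisfies that hypothesis. Here $C\log n/\sqrt\kappa=o(1)$.

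In both cases the $k$-PC instance has $\kappa b/4=\Theta(n)$ vertices and is hard under the relevant conjecture. If the success probability were bounded below along a subsequence, Theorem 10.1 would contradict that conjecture. For submatrix localization, the same choices of $\kappa$ apply directly. ∎

## 11 Sparse PCA and Supervised Problems

In this section, put $m=4\lfloor\min\{n,d\}/4\rfloor$. Then $k=o(\sqrt m)$, and $m$ is polynomially related to $n$. Each reduction first produces samples in dimension $m$. It then appends $d-m$ standard coordinates and applies one uniform permutation to the coordinates of all samples. This makes the support a uniform $k$-subset of $[d]$, and we omit this step below.

### 11.1 Sparse PCA

*Proof of Theorem 3.2.* By Lemma 7.2(1), the Gaussian source with signal $xx^\top$ is hard. Its first matrix is $\ell vv^\top+W_1$, where $v=x/\sqrt k$ and $\ell=\mu k$. The hypothesis gives
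$$|\theta|\le\frac{c_0k}{12\sqrt{n\log n}}=\frac{\ell}{2R}=o(1).$$
Apply Theorem 9.1 with every $\theta_i=\theta$. ∎

### 11.2 Mixtures of Sparse Linear Regressions and Robustness

We use the decomposition of regression data from [BB20, Section 4.4]. Put $\theta_0=\tau^2/(1+\tau^2)$. If $(X,y)\sim\mathrm{LR}(\xi\tau v)$ with $\xi\in\{-1,1\}$, then $y\sim\mathcal N(0,1+\tau^2)$ and
$$X\mid y\;\sim\;\mathcal N\Big(\frac{\xi\tau y}{1+\tau^2}\,v,\;I-\theta_0vv^\top\Big).\tag{11.1}$$
Replacing $y$ by $|y|$ maps MSLR to USLR, so it suffices to treat MSLR and RSLR.

In both reductions we sample the labels $y_1,\dots,y_n$ independently from $\mathcal N(0,1+\tau^2)$. Since $\tau=o(1)$, we have $\max_i|y_i|\le\Lambda$ with probability $1-o(1)$.

*Proof of Theorem 3.3(1).* Take $\kappa=\lfloor\sqrt n/\log n\rfloor$. By Lemma 7.2(3), the Gaussian source with signal $xz^\top$ is hard. Let $\nu$ be the centered law that equals $1$ with probability $1-\epsilon$ and $-(1-\epsilon)/\epsilon$ with probability $\epsilon$. The reduction has four steps.

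1. Apply Bipartite-Negative-Spike to $M_1,M_2$ with $\theta=2\theta_0$, obtaining $Y$.
2. Sample $A\in\mathbb R^{n\times\kappa b}$ with i.i.d. entries from $\nu$ on the blocks $I_j\times E_j$ and zeros elsewhere.
3. Compute $Q=\mathrm{Rot}(\mathcal L,M_3)$, where
$$\mathcal L(M)=\frac{\sqrt2\,\tau}{\mu(1+\tau^2)\sqrt k}\,MA^\top\operatorname{diag}(y).$$
4. Output the pairs $(X_i,y_i)$, where $X_i=(Y_i+Q_i)/\sqrt2$.

The hypothesis on $\tau$ gives $2\theta_0\le\mu^2k\kappa/(144n)$, and $k\kappa\le n$. So Theorem 9.2 applies in Step 1.

The law $\nu$ has variance at most $1/\epsilon$ and is bounded by $1/\epsilon$. Moreover, $\epsilon b\ge\log n$. By Fact 6.2 and a union bound over blocks, $\|A\|\le6\sqrt{b\log n/\epsilon}$ with probability $1-o(1)$. On this event and the event $\max_i|y_i|\le\Lambda$,
$$\|\mathcal L\|^2\le\frac{C\tau^2n\log^3n}{\epsilon k\kappa}\le1.$$

Under $H_1$, fix $(x,z)$. The vector $\xi=Az$ has i.i.d. coordinates with law $\nu$ and is independent of $y$. By Lemma 7.1, with probability $1-o(1)$,
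$$Q_i=\frac{\sqrt2\,\xi_i\tau y_i}{1+\tau^2}\,v+Z_i\qquad\text{for all }i,$$
where $Z$ is standard and independent of $(\xi,y)$.

The matrix $Y$ is independent of $(\xi,y,Z)$. Its columns are within total variation $o(1)$ of i.i.d. samples from $\mathcal N(0,I-2\theta_0vv^\top)$. So, up to total variation $o(1)$, the output pairs are i.i.d., and $X_i$ given $(\xi_i,y_i)$ has the law displayed in (11.1).

The component $\xi_i=1$ has weight $1-\epsilon$ and is exactly $\mathrm{LR}(\tau v)$. Taking the other component as $\mathcal D$ gives an RSLR instance. When $\epsilon=1/2$, the other component is $\mathrm{LR}(-\tau v)$, which gives MSLR.

Under $H_0$, the matrices $Y$ and $Q$ are standard and independent of each other and of $y$. The output then has exactly the null law. ∎

*Proof of Theorem 3.3(2).* Start from the Gaussian source with signal $xx^\top$. Put
$$a_i=\frac{\tau y_i}{1+\tau^2},\qquad\theta_i=a_i^2-\theta_0.$$
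If $\max_i|y_i|\le\Lambda$, then $|\theta_i|\le16\tau^2\log n\le\mu k/(2R)=o(1)$. On this event, apply Signed-Spike with these targets and $\ell=\mu k$, and pair its columns with the labels. Otherwise output anything. Under $H_0$, the result is within $o(1)$ of the null law.

Under $H_1$, condition on $v$ and on labels satisfying this bound. By Theorem 9.1, we may treat the output columns as independent samples from $\mathcal N(0,I+\theta_ivv^\top)$. By (11.1), this law differs from the conditional MSLR law only along $v$. After rescaling that coordinate, we must compare $\mathcal N(0,1)$ with
$$\mathcal P_r=\tfrac12\mathcal N(r,1-r^2)+\tfrac12\mathcal N(-r,1-r^2)$$
at $r=r_i$, where $r_i^2=a_i^2/(1+\theta_i)\le2\tau^2y_i^2=o(1)$.

Let $\mathrm{He}_j$ be the probabilists' Hermite polynomials and let $\xi$ be a uniform sign. For $G\sim\mathcal P_r$, we have $\mathbb E\,\mathrm{He}_j(G)=r^j\,\mathbb E\,\mathrm{He}_j(\xi)$. This vanishes for odd $j$ and for $j=2$. Cramér's inequality [Ind61] states that $|\mathrm{He}_j(t)|\le\sqrt{j!}\,e^{t^2/4}$. Parseval's identity therefore gives
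$$\chi^2\big(\mathcal P_r\,\|\,\mathcal N(0,1)\big)=\sum_{j\ge1}\frac{r^{2j}\big(\mathbb E\,\mathrm{He}_j(\xi)\big)^2}{j!}\le\frac{e^{1/2}r^8}{1-r^4}.$$

Since KL divergence is at most $\chi^2$ divergence, the conditional KL divergence over all samples is at most $C\tau^8\sum_iy_i^8$. The expectation of this bound is
$$O(n\tau^8)=O\Big(\frac{k^4}{n\log^6n}\Big)=o(1).$$
Pinsker's and Jensen's inequalities now show that the output is within total variation $o(1)$ of MSLR. ∎
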